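\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
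\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Global quantizable functions]{Global quantizable functions on K\"ahler manifolds\\ and varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chan, Leung and Li showed that the quantizable functions on a K\"ahler manifold $X$ form a sheaf of twisted differential operators. For compact $X$, we prove that the classical limits of the global sections of this sheaf are locally dense among smooth functions if and only if $X$ is projective and $\PP(TX)$ is of Fano type. In that case their theorem holds for global sections, at every level. We also prove the conjecture of Greb--Wong and H\"oring--Peternell that the canonical extension of $X$ is affine if and only if $TX$ is nef and big.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To quantize a compact phase space $(X,\omega)$, one needs an algebra of global observables which acts on a Hilbert space and is large enough to approximate the classical observables. Formal deformation quantization provides a large algebra but no action. Geometric quantization provides the Hilbert space, but lets very few functions act on it.

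For a K\"ahler manifold, Chan, Leung and Li \cite{CLL} found an object between the two. Let $\alpha=\sum_{i\geq1}\hbar^i\alpha_i$ be a polynomial whose coefficients are closed $(1,1)$-forms. By setting $\hbar=1/k$ in a Fedosov connection, they obtained the sheaf $\mathcal C^\infty_{\alpha,k}$ of \emph{quantizable functions of level $k$}. It is filtered by order and has a symbol map $\sigma$ to smooth functions. Their main theorems say that it is a sheaf of twisted differential operators (TDO), so that
\begin{equation}\label{eq:CLL}
\gr\mathcal C^\infty_{\alpha,k}\cong\Sym TX,
\end{equation}
and that in the Berezin--Toeplitz case it is the sheaf $\D(L^{\otimes k})$ of holomorphic differential operators on a power of the prequantum line bundle. Yau \cite{Yau} extended the latter isomorphism to vector bundles.

These are theorems about sheaves, whereas only the algebra $C^\infty_{\alpha,k}(X)$ of global sections acts on $H^0(X,L^{\otimes k})$. Quantizable functions are described in \cite{CLL} as dense when $k\to\infty$, but the question of when there are enough global ones is not settled there. In this paper we answer it. Let $\cQ(X)$ be the set of \emph{classical limits}: the uniform limits, along sequences $k\to\infty$, of the symbols of elements of $C^\infty_{\alpha,k}(X)$ whose orders stay bounded. We call $\cQ(X)$ \emph{locally dense} if every point has a neighborhood $U$ such that every smooth function on $X$ is a limit in $C^\infty(U)$ of elements of $\cQ(X)$.

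\begin{thm}[= Theorem \ref{thm:main}]\label{intro:main}
Let $(X,\omega)$ be a compact K\"ahler manifold, and let $\alpha$ be as above. The following are equivalent.
\begin{enumerate}
\item $\cQ(X)$ is locally dense.
\item Finitely many elements of $\cQ(X)$ embed $X$ as a totally real submanifold of some $\C^N$.
\item The canonical extension $Z$ of $(X,[\omega])$ is quasi-affine.
\item $X$ is projective and $\PP(TX)$ is of Fano type.
\end{enumerate}
\end{thm}

Here $Z$ is the cotangent bundle twisted by $[\omega]$; see Section \ref{sec:limits}. Condition (4) involves neither $\omega$ nor $\alpha$, and it forces $X$ to be rationally connected. Under this condition, the isomorphism \eqref{eq:CLL} passes to global sections.

\begin{thm}[= Theorem \ref{thm:global}]\label{intro:global}
Under the conditions of Theorem \ref{intro:main}, for every $k\in\C\setminus\{0\}$ we have
$$\gr C^\infty_{\alpha,k}(X)\cong H^0(X,\Sym TX),$$
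and this algebra is finitely generated of dimension $2\dim X$. Every global quantizable function of level $k$ is the value at $\hbar=1/k$ of a global formal quantizable function.
\end{thm}

The manifold $Z$ is a complexification of $X$, and brane quantization \cite{GuW} asks for complexifications with many regular functions, such as affine ones. Following a question of Greb and Wong \cite{GW}, H\"oring and Peternell conjectured a characterization of the affine case \cite[Conjecture 1.1, second part]{HP}. We prove it.

\begin{thm}[= Theorem \ref{thm:affine}]\label{intro:affine}
The canonical extension of a compact K\"ahler manifold $X$, for any K\"ahler class, is affine if and only if $TX$ is nef and big.
\end{thm}

It was known that $TX$ is big if $Z$ is affine \cite{GW}, that $Z$ is affine if $TX$ is nef and big, and that the conjecture holds for projective surfaces \cite{HP}. Condition (4) was studied by Fu and Liu \cite{FL}. They showed that, for $TX$ big, it holds exactly when the affine closure of $T^*X$ is a symplectic variety.

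The main difficulty is to prove that the Cox ring of the natural compactification of $Z$ is finitely generated. We do this by a continuity method. Its key step, Theorem \ref{thm:pole}, bounds the poles of a holomorphic tensor by log discrepancies, with a constant that stays fixed as a klt pair degenerates. The proof applies the Bochner formula to metrics with prescribed Ricci curvature, an idea going back to Enoki \cite{Enoki}. It also uses the special Fujita approximations conjectured by C.~Li and obtained by Trusiani \cite{Tru}, and Green function bounds of the kind proved in \cite{GPSS,GT}. The implication from (4) to (1) uses in addition the quantization theory of Bezrukavnikov--Kaledin \cite{BK} and Losev \cite{Los}. Remark \ref{rmk:open} says what is not proved here.

\subsection*{Conventions}
\begin{itemize}
\item $X$ is compact and connected, of dimension $n\geq1$. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. A potential of a form $\beta$ is a local solution of $dd^c\rho=\beta$.
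\item $\PP(V)$ is the bundle of lines in $V^*$. We often write line bundles additively and omit pull-backs.
\item A projective manifold $W$ is \emph{of Fano type} if there is a klt pair $(W,B)$ with $-K_W-B$ ample. Equivalently, $-K_W$ is big and there is a klt pair $(W,B)$ with $B\sim_\Q-K_W$. Such a manifold is rationally connected \cite{Zhang} and has a finitely generated Cox ring \cite[Corollary 1.3.2]{BCHM}.
\end{itemize}

\section{Quantizable functions and the canonical extension}

\subsection{A family of sheaves of algebras}

\begin{defn}
Let $h\in\C$ and let $\beta$ be a closed complex $(1,1)$-form on $X$. On a coordinate chart with a potential $\rho$ of $\beta$, let $\D_{h,\beta}$ be the algebra of finite sums $\sum_I\xi^Ig_I$ with $g_I$ holomorphic, subject to
$$[\xi_i,\xi_j]=0,\qquad [g,\xi_j]=h\,\partial_jg.$$
These algebras are glued as follows. The element $\sum\xi_jv^j$ attached to a holomorphic vector field $v$ is independent of the coordinates, and another potential $\rho'$ gives $\xi_j'=\xi_j+\partial_j(\rho'-\rho)$.
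\end{defn}

The elements of degree at most $m$ in $\xi$ form a vector bundle $\D^{\leq m}_{h,\beta}$, and $\gr\D_{h,\beta}=\Sym TX$. Up to isomorphism, $\D_{h,\beta}$ depends only on $(h,[\beta])$, and it is unchanged when this pair is multiplied by a nonzero constant.

Let $\mathcal C^\infty_{q,\hbar}$ be the sheaf of formal quantizable functions and let $ev_k:\mathcal C^\infty_{q,\hbar}\to\mathcal C^\infty_{\alpha,k}$ be evaluation at $\hbar=1/k$. Let $u_j$ be the derivative in $z^j$ of a potential of $\omega-\alpha$. By \cite[Example 2.14 and Proposition 2.15]{CLL}, holomorphic functions $g$ and the $u_j$ are formal quantizable, and their flat sections give
$$f\star g=fg,\qquad f\star u_j=(u_j+\hbar\partial_j)f.$$
(Another normalization of potentials changes these formulas by nonzero constants, which play no role below.) So $\xi_j\mapsto u_j$ defines a morphism of sheaves of $\C[\hbar]$-algebras
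\begin{equation}\label{eq:symbol}
\D_{\hbar,\omega-\alpha}\to\mathcal C^\infty_{q,\hbar},\qquad \sum\xi^Ig_I\mapsto\sum g_I\,(u+\hbar\partial)^I1.
\end{equation}
Composing with $ev_k$ gives a filtered morphism
\begin{equation}\label{eq:level}
\D_{1/k,\,\omega-\alpha(1/k)}\longrightarrow\mathcal C^\infty_{\alpha,k}.
\end{equation}
It is an isomorphism on graded pieces by \cite[Proposition 3.4]{CLL}, hence an isomorphism. Under it, $\sigma$ is given by \eqref{eq:symbol} at $\hbar=1/k$.

\subsection{Classical limits}\label{sec:limits}

For a closed real $(1,1)$-form $\beta$ on a complex manifold $M$, let $J_\beta$ be the smooth bundle $\C\oplus T^*M$ with the following holomorphic structure. Its local holomorphic sections are the pairs $(t,\xi-t\,\partial\rho)$, where $t$ is a holomorphic function, $\xi$ is a holomorphic $1$-form and $\rho$ is a potential of $\beta$. Thus $J_\beta$ is an extension of $\OO_M$ by $T^*M$.

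Let $\cZ$ be the total space of $J_\omega$ over $X$, with local coordinates $(z,\xi,t)$. The \emph{canonical extension} is $Z=\{t=1\}$, and $\{t=0\}$ is $T^*X$. We write $\OO(Z)$ and $R=\bigoplus R_m=\OO(\cZ)$ for the algebras of holomorphic functions that are polynomial along the fibers. Then
$$\OO(Z)=H^0(X,\D_{0,\omega}),\qquad R_m\cong H^0(X,\D^{\leq m}_{0,\omega}).$$
We call $Z$ \emph{quasi-affine} (respectively \emph{affine}) if finitely many elements of $\OO(Z)$ embed it as a locally closed (respectively closed) algebraic subvariety of $\C^N$. For projective $X$ these are the usual notions for the natural algebraic structure of $Z$. It matters that we use this structure: for a torus, $Z$ is biholomorphic to $(\C^*)^{2n}$ \cite{GW}.

The equation $\xi=\partial\rho$ defines a smooth section $\iota:X\to Z$. Since $\omega$ is nondegenerate, $\iota^*$ identifies the holomorphic cotangent space of $Z$ with the complexified cotangent space of $X$. In particular $\iota^*$ is injective on $\OO(Z)$.

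\begin{lem}\label{lem:limits}
We have $\cQ(X)\subset\iota^*\OO(Z)$.
\end{lem}

\begin{proof}
Let $\sigma(\gamma_k)\to f\neq0$, with $\gamma_k$ of order at most $m$. Let $\|\gamma_k\|$ be the maximum of its coefficients $g_I$ on a fixed finite cover by relatively compact charts. The transition matrices of the bundles in \eqref{eq:level} converge to those of $\D_{0,\omega}^{\leq m}$. By Montel's theorem, a subsequence of $\gamma_k/\|\gamma_k\|$ converges to a nonzero $q\in\OO(Z)$. By \eqref{eq:symbol} the symbols converge to $\iota^*q\neq0$. Hence $f$ is a multiple of $\iota^*q$.
\end{proof}

\subsection{A holomorphic pairing}

Put $W=\PP(J_\omega^*)$ and $\zeta=\OO_W(1)$, and write $\pi$ for the projections to $X$. Then
$$\dim W=2n,\qquad -K_W=(n+1)\zeta,\qquad H^0(W,m\zeta)=R_m.$$
The divisor $\{t=0\}\subset W$ is $\PP(TX)$, and its complement is $Z$.

Let $\Pi$ be the Poisson tensor on $\cZ$ defined by the symplectic form $\sum d\xi_j\wedge dz^j$ on the level sets of $t$, with $\Pi(dz^j)=\partial/\partial\xi_j$. To a local holomorphic section $s=(\tau,\eta-\tau\partial\rho)$ of $J_{\pi^*\omega}$ on $\cZ$ we attach the vector field
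\begin{equation}\label{eq:field}
\partial_s=\tau\frac{\partial}{\partial t}+\Pi(\eta).
\end{equation}
This is independent of the potential. Indeed, replacing $\rho$ by $\rho+g+\bar g$ replaces $\xi$ by $\xi+t\,dg$, $\eta$ by $\eta+\tau\,dg$, and $\partial/\partial t$ by $\partial/\partial t-\Pi(dg)$. If $s$ is pulled back from a local section of $J_\omega$ on $X$, then $\partial_s$ is the derivative along the fibers of $\cZ$ in the direction $s$.

Fix a Hermitian metric on $\zeta$, with curvature $\theta$. A nonzero meromorphic section $f$ of $j\zeta$ defines a meromorphic section
$$d\log f:=(j,\partial\log|f|^2)$$
of $J_\theta$. This notation identifies $J_\theta$ with the bundle of $\C^*$-invariant $1$-forms on the complement of the zero section of $\cZ$. Since $\partial/\partial t$ and $\Pi$ have degree $-1$, we obtain a holomorphic pairing on $W$:
\begin{equation}\label{eq:pairing}
\Theta:J_{\pi^*\omega}\otimes J_\theta\to\zeta^{-1},\qquad \Theta(s,d\log f)=\partial_sf/f.
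\end{equation}

\section{Poles of tensors via Monge--Amp\`ere equations}\label{sec:pole}

In this section $W$ is any projective manifold of dimension $d\geq2$, and $\zeta$ is a big line bundle with $-K_W=e\zeta$ for an integer $e\geq1$. We define $\theta$ and $d\log f$ as above.

Let $\mathfrak b_r$ be the base ideal of $|r\zeta|$. For a prime divisor $F$ over $W$, let $A(F)$ be its log discrepancy, and put
$$o_r(F)=\tfrac1r\ord_F\mathfrak b_r,\qquad o(F)=\lim_{r\to\infty}o_r(F).$$
Every effective divisor $D$ satisfies $\ord_FD\leq C_DA(F)$ for all $F$, since its log canonical threshold is positive. By \cite[Theorem 11.2.21]{Laz}, there is a fixed effective $D$ with $\mathcal J(\|r\zeta\|)(-D)\subset\mathfrak b_r$ for $r\gg0$. Subadditivity gives $\ord_F\mathcal J(\|r\zeta\|)\leq r\,o(F)$. Hence
\begin{equation}\label{eq:uniform}
o(F)\leq o_r(F)\leq o(F)+\tfrac Cr A(F)\qquad(r\gg0),
\end{equation}
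with $C$ independent of $F$ and $r$.

\begin{thm}\label{thm:pole}
Let $c\geq e$ be rational, let $\Gamma\sim_\Q(c-e)\zeta$ be effective, and put
$$a(F)=A(F)-c\,o(F)+\ord_F\Gamma.$$
Assume that there is $\epsilon>0$ with $a(F)\geq\epsilon A(F)$ for all $F$. Let $\beta$ be a closed real $(1,1)$-form and $\Theta:J_\beta\otimes J_\theta\to\zeta^{-1}$ a holomorphic pairing. Then
$$\ord_F\Theta(s,d\log f)\geq-o(F)-5a(F)$$
for every $F$, every rational section $s$ of $J_\beta$ regular at the generic point of the center of $F$, and every nonzero rational section $f$ of a multiple of $\zeta$.
\end{thm}

The point is that the conclusion does not involve $\epsilon$. We need two lemmas. The first is a case of the special Fujita approximation of \cite{Tru}, and the second follows the method of \cite{GPSS,GT}. Both are proved, in the form used here, in Appendix \ref{app}.

\begin{lem}\label{lem:fujita}
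For every $\eta>0$ there are a projective manifold $Y$, a birational morphism $Y\to W$ and a decomposition $\zeta\sim_\Q\Lambda+E$ on $Y$, with $\Lambda$ ample and $E$ effective, such that
$$\Lambda^d>\tfrac12\vol\zeta,\qquad (E+K_{Y/W})\cdot\Lambda^{d-1}<\eta.$$
Every higher smooth projective model also has such a decomposition.
\end{lem}

On a compact K\"ahler manifold $(Y,\omega_Y)$ of dimension $d$, we write $\tr\gamma=\gamma\wedge\omega_Y^{d-1}/\omega_Y^d$, $\Delta=\tr dd^c$ and $|\partial w|^2=\tr(dw\wedge d^cw)$. Let $\nu_Y$ be the volume form normalized to have mass one. We use it to identify functions with measures, and write $\bar w=\int w\,d\nu_Y$.

\begin{lem}\label{lem:green}
Suppose that $\osc\varphi\leq C_0$ whenever $\omega_Y+dd^c\varphi$ is K\"ahler and $(\omega_Y+dd^c\varphi)^d\leq3^d\omega_Y^d$. Then there is $M=M(d,C_0)$ with the following properties for $w\in L^1(Y)$ and $C_1\geq0$.
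\begin{enumerate}
\item If $\Delta w\geq-C_1-\mu$ for a positive measure $\mu$, then
$$\int(w-\bar w-MC_1)_+\,d\nu_Y\leq M\mu(Y).$$
\item If $\Delta w$ is a measure of total variation at most $C_1$, then $\|w-\bar w\|_{L^1}\leq MC_1$. If moreover $w$ is smooth outside a proper analytic subset, then $\nu_Y\{|\partial w|>T\}\leq(M+1)C_1/T$ for all $T>0$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:pole}]
\emph{Step 1: a measure on $W$.}
Fix a K\"ahler form $\omega_W$, a volume form $dV$ with Ricci form $e\theta$, and a large $r$. Let $\phi=\frac1r\log\sum|f_i|^2$ for a basis $(f_i)$ of $H^0(W,r\zeta)$, scaled so that $\phi\leq0$. Let $|s_\Gamma|$ be the norm of a multivalued section of $(c-e)\zeta$ defining $\Gamma$. By \eqref{eq:uniform} we have $A-c\,o_r+\ord\Gamma\geq\frac\epsilon2A$. A computation on a log resolution then shows that
$$\nu=\mathrm{const}\cdot e^{-c\phi}|s_\Gamma|^2dV$$
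has density in $L^p(dV)$ for some $p>1$. We normalize $\nu$ to have mass one.

Fix a neighborhood $O$ of a general point of the center of $F$ on which $s$ is bounded. Let $T\geq1$ be a parameter. We will choose a model $Y$ depending on $T$, and then $\delta>0$ small depending on $T$ and $Y$. \emph{Constants denoted by $C$ do not depend on $T$, $Y$ or $\delta$.}

\emph{Step 2: metrics on a high model.}
Take $(Y,\Lambda,E)$ from Lemma \ref{lem:fujita} with $\eta=1/T$, such that $Y$ is a log resolution of $\mathfrak b_r$ and $\Gamma$. If $H$ is a fixed ample class on $W$ with $H-\zeta$ effective, then $\Lambda^j\cdot H^{d-j}\leq H^d$ for all $j$. So the intersection numbers of $\Lambda$ with fixed classes from $W$ are bounded by $C$.

Write $\mathfrak b_r\OO_Y=\OO_Y(-rB)$ with $B=\sum b_iD_i$. Then $\theta+dd^c\phi=\theta'+[B]$ with $\theta'\geq0$ smooth. Choose Hermitian metrics on $\OO(D_i)$, with curvatures $\theta_i$, and defining sections $y_i$. For a smooth volume form $dV_Y$ we have
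$$\nu=\prod|y_i|^{2a_i}dV_Y,\qquad \sum a_iD_i=K_{Y/W}+\Gamma-cB,\qquad a_i>-1.$$
Define a smooth probability measure and a smooth function by
$$\nu_\delta=\mathrm{const}\cdot\prod(|y_i|^2+\delta)^{a_i}dV_Y,\qquad
\phi_\delta=\phi+\sum b_i\log(1+\delta|y_i|^{-2}).$$
As $\delta\to0$, the densities of $\nu_\delta$ are bounded in some $L^{q}(dV_Y)$ with $q>1$, and converge in $L^1$ to that of $\nu$. Also $\phi\leq\phi_\delta\leq1$ for small $\delta$.

By the Calabi--Yau theorem there is a K\"ahler form $\omega_\delta\in c_1(\Lambda)$ with $\omega_\delta^d=\Lambda^d\nu_\delta$. From now on $\tr$, $\Delta$ and norms of forms refer to $\omega_\delta$. With $\chi_i=\theta_i+dd^c\log(|y_i|^2+\delta)$ we have
$$\Ric\omega_\delta=c\theta'-\sum a_i\chi_i,\qquad \theta+dd^c\phi_\delta=\theta'+\sum b_i\chi_i,\qquad \chi_i\geq\frac{\delta\,\theta_i}{|y_i|^2+\delta}.$$
Let $\omega_0\in c_1(\Lambda)$ be a K\"ahler form independent of $\delta$, to be chosen in Step 3. Put $\varepsilon_\delta=C_Y\sum\delta/(|y_i|^2+\delta)$, with $C_Y$ large depending on $Y$. Since $b_i\geq0$ and $a_i+cb_i\geq0$, the form
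\begin{equation}\label{eq:ricci}
\varrho=c(\theta+dd^c\phi_\delta)+\varepsilon_\delta\omega_0
\quad\text{satisfies}\quad \varrho\geq0,\quad\varrho\geq\Ric\omega_\delta.
\end{equation}

\emph{Step 3: Lemma \ref{lem:green} applies with a uniform constant.}
By the uniform Skoda--Tian estimate and H\"older's inequality, there is $0<\kappa\leq\frac12$ such that $\int e^{-2\kappa v}d\nu\leq C$ for all $\theta$-psh functions $v$ on $W$ with $\sup v\geq0$.

Take any K\"ahler form $\omega_1\in c_1(\Lambda)$ and write $\omega_1+[E]=\theta+dd^c\psi_1$. Let $u^*$ be the largest $\omega_1$-psh function with $u^*+\psi_1\leq0$; it is bounded. By Demailly's regularization there is a smooth strictly $\omega_1$-psh function $u_0\geq u^*$ such that $\psi_0=u_0+\psi_1$ satisfies $\int e^{\psi_0}d\nu\leq2$. Set $\omega_0=\omega_1+dd^cu_0$.

Let $u$ be $\omega_0$-psh with $\sup u=0$. Then $u+\psi_0$ descends to a $\theta$-psh function on $W$, and $\sup(u+\psi_0)\geq0$. Indeed, otherwise $u+u_0+\epsilon'\leq u^*\leq u_0$ for some $\epsilon'>0$. The Cauchy--Schwarz inequality now gives
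$$\int e^{-\kappa u}d\nu\leq\Big(\int e^{-2\kappa(u+\psi_0)}d\nu\Big)^{1/2}\Big(\int e^{2\kappa\psi_0}d\nu\Big)^{1/2}\leq C.$$
By \cite[Theorem A]{DGG}, this bound implies that the solution of $(\omega_0+dd^cu)^d=\Lambda^dg\nu$ has oscillation bounded in terms of $d$, $\kappa$, $C$ and $\|g\|_{L^2(\nu)}$ only.

We now replace $\nu$ by $\nu_\delta$. By Ko\l odziej's stability theorem \cite{Kol}, on the fixed manifold $(Y,\omega_0)$, two densities that are bounded in $L^q$ and close in $L^1$ have solutions that are uniformly close modulo constants. Apply this to $g\nu_\delta$ and $g\nu/\int g\,d\nu$, where $0\leq g\leq3^d$. For small $\delta$, we find that every K\"ahler form $\omega_0+dd^cu$ with volume form at most $3^d\omega_\delta^d$ has $\osc u\leq C$. This includes $\omega_\delta$ itself. So Lemma \ref{lem:green} holds for $\omega_\delta$ with $M\leq C$.

Since the potentials of $\omega_\delta$ are bounded, the Chern--Levine--Nirenberg inequality bounds $\int|\log|y_i||\,\omega_0\wedge\omega_\delta^{d-1}$ independently of $\delta$. Splitting $Y$ along $|y_i|^2=\sqrt\delta$, we obtain
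\begin{equation}\label{eq:cln}
\int\varepsilon_\delta\tr\omega_0\,d\nu_\delta\to0\qquad(\delta\to0).
\end{equation}

\emph{Step 4: the Bochner inequality.}
Put $\beta_1=\beta$ and $\beta_2=\theta$. Let $\beta_i'=\beta_i+dd^cg_i$ be their $\omega_\delta$-harmonic representatives on $Y$. The trace of $\beta_i'$ is constant, so the Hodge--Riemann identity expresses $\int|\beta_i'|^2d\nu_\delta$ through intersection numbers. Also $|\tr\beta_i|\leq C\tr\omega_W$. Thus
\begin{equation}\label{eq:harmonic}
\int\big(|\beta_i'|^2+|\Delta g_i|+\tr\omega_W\big)d\nu_\delta\leq C.
\end{equation}

Let $J_i$ be the bundle $J_{\beta_i}$ formed on $Y$, with the metric
$$|(t,\eta)|^2=T^2|t|^2+|\eta-t\,\partial g_i|^2.$$
The second fundamental form of this extension is a constant multiple of $\beta_i'/T$. As $\beta_i'$ is harmonic, the mean curvature (the trace $\tr$ of the curvature) has no off-diagonal terms. Its diagonal terms differ from those of $\OO_Y\oplus T^*Y$ by $O(|\beta_i'|^2/T^2)$. By \eqref{eq:ricci}, the mean curvature of $J_i^*$ is therefore at most $\tr\varrho+C|\beta_i'|^2/T^2$.

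The pull-back of $J_{\beta_i}$ from $W$ maps to $J_i$, and the determinant of this map has divisor $K_{Y/W}$. So $\Theta$, which we may assume nonzero, is a meromorphic section of $J_1^*\otimes J_2^*\otimes\zeta^{-1}$ with poles bounded by $2K_{Y/W}$. Hence, as distributions,
$$\Delta\log|\Theta|^2\geq-2\tr\varrho+\tr\theta-CT^{-2}\sum|\beta_i'|^2-2\tr[K_{Y/W}].$$
Write $\omega_\delta+[E]=\theta+dd^c\psi$ with $\sup\psi=0$, and put
$$w=\log|\Theta|^2+2c\,\phi_\delta-(2c-1)\psi.$$
The terms containing $\tr\theta$ cancel, and we get $\Delta w\geq-(2c-1)-\mu$, where
$$\mu=(2c-1)\tr[E]+2\tr[K_{Y/W}]+2\varepsilon_\delta\tr\omega_0+CT^{-2}\sum|\beta_i'|^2.$$
By the choice of $Y$, \eqref{eq:cln} and \eqref{eq:harmonic}, we have $\mu(Y)\leq C/T$ for small $\delta$.

We claim that $\bar w\leq C$. The measure $\Delta w$ has total mass zero, so its total variation is at most $C$, and $\|w-\bar w\|_{L^1}\leq C$. It therefore suffices to show that $w\leq C$ on a set of $\nu_\delta$-measure at least $1/2$. Where $Y\to W$ is an isomorphism,
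$$|\Theta|^2\leq C(1+\tr_{\omega_W}\omega_\delta)^2(1+|\partial g_1|^2)(1+|\partial g_2|^2).$$
The functions $\tr_{\omega_W}\omega_\delta$ and $\psi$ are bounded in $L^1(dV)$. The measure $\nu$ has density in $L^p(dV)$, and $\nu_\delta$ is as close to $\nu$ as we wish. The functions $|\partial g_i|$ are controlled by \eqref{eq:harmonic} and Lemma \ref{lem:green}(2). So each of these four functions is bounded by $C$ outside a set of measure $1/8$, and the claim follows. Lemma \ref{lem:green}(1) now gives
\begin{equation}\label{eq:w}
\nu_\delta\{w>C\}\leq C/T.
\end{equation}

\emph{Step 5: integrability.}
By the Poincar\'e--Lelong formula, $\Delta\log|f|^2$ has total variation at most $C$. By Lemma \ref{lem:green}(2) and \eqref{eq:harmonic}, the functions $|\partial\log|f|^2|$, $|\partial g_i|$ and $\tr\omega_W$ are at most $T$ outside a set of $\nu_\delta$-measure $C/T$. On the rest of $O$ we have $|s|\leq CT$ and $|d\log f|\leq CT$.

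Let $\psi_{\max}$ be the largest nonpositive $\theta$-psh function on $W$. Its generic Lelong number along $F$ is $o(F)$ \cite{Bou}. Consider
$$\Phi=|\Theta(s,d\log f)|^2\exp\big(2c\phi-(2c-1)\psi_{\max}\big).$$
This function does not depend on $T$, $Y$ or $\delta$. We have $\phi\leq\phi_\delta$ and $\psi\leq\psi_{\max}$, so $\Phi\leq|s|^2|d\log f|^2e^w$. Use \eqref{eq:w}, and take $\delta$ so small that $\|\nu-\nu_\delta\|\leq1/T$. This yields
$$\nu\big(O\cap\{\Phi>CT^4\}\big)\leq C/T\qquad\text{for all }T\geq1.$$
Hence $\Phi^{1/5}$ is $\nu$-integrable on $O$. At a general point of $F$ above $O$, this forces
$$A(F)-c\,o_r(F)+\ord_F\Gamma+\tfrac15\big(\ord_F\Theta(s,d\log f)+2c\,o_r(F)-(2c-1)o(F)\big)>0.$$
Letting $r\to\infty$ proves the theorem.
\end{proof}

\section{Varieties of Fano type from quantizable functions}

We return to $W=\PP(J_\omega^*)$.

\subsection{The continuity method}

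\begin{prop}\label{prop:fano}
Suppose that the differentials of the elements of $\OO(Z)$ span $T^*Z$ at every point of $\iota(X)$. Then $X$ is projective and $W$ is of Fano type.
\end{prop}

\begin{proof}
By compactness, the elements of a single $R_m$ have this property. So $\zeta$ is big. Thus $W$ and $X$ are Moishezon and K\"ahler, hence projective.

Consider the fiberwise linear functions $\partial_{s_1}\cdots\partial_{s_{m-1}}f$, where $f\in R_m$ and the $s_i$ are local sections of $J_\omega$. They generate $J_\omega^*$. Otherwise, some nonzero vector $s$ in a fiber $J_{\omega,x}$ would satisfy $\partial_sf=0$ on that fiber for all $f\in R_m$. Taking $f=t^m$ shows that $s$ is tangent to $Z$, which contradicts the hypothesis at $\iota(x)$.

Choose an effective divisor $H$ on $X$ with $\zeta+\pi^*H$ ample. Choose $j$ and an effective $G'\sim j\zeta-\pi^*H$, and put $G=G'+\pi^*H$. Since $(j+1)\zeta-G'$ is ample, we have $(j+1)o(F)\leq\ord_FG$. Hence, for a constant $C_G$ and all $F$,
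\begin{equation}\label{eq:G}
o(F)\leq\ord_FG-j\,o(F)\leq C_GA(F).
\end{equation}
For rational $b\geq0$ put
$$a_b(F)=A(F)-(n+1)o(F)+b\big(\ord_FG-j\,o(F)\big).$$
Call $b$ \emph{good} if $a_b\geq\epsilon A$ for some $\epsilon>0$. By \eqref{eq:G}, $b=n+1$ is good.

Let $b$ be good. Apply Theorem \ref{thm:pole} to the pairing \eqref{eq:pairing}, with $\Gamma=bG$ and $c=n+1+bj$. It shows that a derivative $\partial_s$, with $s$ regular at the center of $F$, lowers $\ord_F$ by at most $o(F)+5a_b(F)$. Given $F$, choose $\ell=\partial_{s_1}\cdots\partial_{s_{m-1}}f$ as above, not vanishing at the generic point of the center of $F$. Since $\ord_Ff\geq m\,o(F)$, we get
$$0=\ord_F\ell\geq m\,o(F)-(m-1)\big(o(F)+5a_b(F)\big).$$
So $o(F)\leq5m\,a_b(F)$, and
$$A(F)\leq a_b(F)+(n+1)o(F)\leq\big(1+5m(n+1)\big)a_b(F).$$
Thus every good $b$ satisfies $a_b\geq\epsilon_0A$, with $\epsilon_0>0$ independent of $b$. By \eqref{eq:G}, every rational $b'\geq0$ with $|b-b'|\leq\epsilon_0/(2C_G)$ is then good. After finitely many steps we find that $0$ is good.

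By \eqref{eq:uniform}, the pair $(W,\mathfrak b_r^{(n+1)/r})$ is klt for $r\gg0$. For a general $D\in|r\zeta|$, the divisor $\frac{n+1}rD$ is then a klt boundary $\Q$-linearly equivalent to $-K_W$.
\end{proof}

\subsection{A partial compactification}

Let $V$ be $T^*X$ or $\cZ$. It carries a holomorphic volume form $\Upsilon$, locally $dz\wedge d\xi$ or $dz\wedge d\xi\wedge dt$.

\begin{lem}\label{lem:volume}
Suppose that $X$ is projective and that $\OO(1)$ is big on $\PP(V^*)$. Then $\PP(V^*)$ is of Fano type if and only if there are homogeneous functions $q_1,\dots,q_N\in\OO(V)$ of positive degree such that $\{\max|q_i|\leq1\}$ has finite volume for $|\Upsilon|^2$.
\end{lem}

\begin{proof}
Taking powers, we may assume that the $q_i$ have a common large degree $r$. Let $e$ be the rank of $V$, so that the anticanonical bundle of $\PP(V^*)$ is $\OO(e)$. Integration along lines shows that the volume is finite exactly when $(\sum|q_i|^2)^{-e/r}$ is integrable on $\PP(V^*)$. This says that the ideal $(q_i)$ with exponent $e/r$ is klt.
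\end{proof}

Suppose now that $\PP(V^*)$ is of Fano type. Then $X$ is rationally connected, so $\Pic X$ is a full lattice in $H^2(X,\R)$. The Cox ring $\bigoplus_{L\in\Pic X}H^0(V,L)$ has finitely many generators $p_i\in H^0(V,L_i)$, homogeneous along the fibers. Choose a very ample $H$ on $X$ lying in no proper subspace of $H^2(X,\R)$ spanned by some of the $L_i$, and put
\begin{equation}\label{eq:model}
\cY(V)=\Proj\bigoplus_{j\geq0}H^0(V,jH).
\end{equation}
This is a normal $\C^*$-variety, projective over $\Spec\OO(V)$. It is covered by the invariant affine sets $U_p=\Spec\OO(V_p)$. Here $p$ runs over the monomials in the $p_i$ that are sections of some $jH$ with $j>0$, and $V_p=\{p\neq0\}$. We record three properties.
\begin{enumerate}
\item[(a)] \emph{$V$ is open in $\cY(V)$, and its complement has codimension at least two.} Indeed, $V$ is covered by the affine sets $V_g$ with $g\in H^0(X,H)$, and $V_p\subset U_p$ have the same regular functions.
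\item[(b)] \emph{The $L_i$ occurring in any such $p$ span $H^2(X,\R)$}, by the choice of $H$. They are trivial on $V_p$, so every line bundle on $X$ has a multiple that extends to $\cY(V)$.
\item[(c)] \emph{$|\Upsilon|^2$ has finite mass on compact subsets of $\cY(V)$}, by Lemma \ref{lem:volume} and scaling. As $\Upsilon$ trivializes the canonical sheaf, $\cY(V)$ has canonical singularities.
\end{enumerate}

The proof below uses local trivializations of the family $t:\cY(\cZ)\to\C$, as in the theory of twistor deformations (compare \cite{Nam}).

\begin{prop}\label{prop:model}
Suppose that $X$ is projective and $W$ is of Fano type. Then:
\begin{enumerate}
\item $\PP(TX)$ is of Fano type;
\item $Z$ is quasi-affine;
\item if $Z$ is affine, then $\zeta$ is semiample.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\cY=\cY(\cZ)$ and $N=\cY\setminus\cZ$, and let $\cY_0,\cY_1$ be the fibers of $t$ over $0,1$. Fix a chart $U_p$. By (b), we can write $[\omega]=\sum a_ic_1(L_i)$ using only the $L_i$ occurring in $p$. Choose metrics on the $L_i$ so that this identity holds for the curvature forms. Local frames of the $L_i$ then determine a potential of $\omega$, and so coordinates $(z,\xi,t)$. In these frames and coordinates put
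$$\partial_p=\frac\partial{\partial t}+\sum a_i\Pi(dp_i/p_i),\qquad \lambda_p=\sum\xi_jdz^j-\sum a_i\,dp_i/p_i.$$
As in \eqref{eq:field}, $\partial_p$ is a well-defined vector field of degree $-1$ on $\cZ_p$, and $\lambda_p$ is a well-defined $1$-form on $Z\cap\cZ_p$. Both are algebraic by GAGA. Thus $\partial_p$ is a derivation of $\OO(U_p)$ with $\partial_pt=1$.

(1) Near a point of $\cY_0$, the flow of $\partial_p$ identifies $\cY$ with the product of an open subset of $\cY_0$ and a disc. Put $\Upsilon_0=(\Upsilon/dt)|_{t=0}$. On the regular locus of this product, $\Upsilon$ and $\Upsilon_0\wedge dt$ are nowhere zero. Their ratio extends to a unit by normality. So (c) implies that $|\Upsilon_0|^2$ has finite mass on compact subsets of $\cY_0$. If the $q_i$ are homogeneous generators of $R$, then $\cY_0\cap\{\max|q_i|\leq1\}$ is compact. Also $TX$ is big, since $\zeta$ is big and $R/tR\subset\OO(T^*X)$. Now apply Lemma \ref{lem:volume} to $T^*X$.

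(2) We have $\cY\setminus\cY_0\cong\cY_1\times\C^*$. So $\cY_1$ is normal with canonical singularities, and $\OO(\cY_1)=\OO(Z)$. The morphism $\cY_1\to\Spec\OO(Z)$ is projective with connected fibers. By Zariski's main theorem, it suffices to show that no irreducible complete curve $C\subset\cY_1$ meets $Z$.

By (b), $[\omega]$ extends to a real combination of line bundles on $\cY_1$. The cocycle $\lambda_p-\lambda_{p'}$ represents its Atiyah class, up to a constant factor. On a klt variety, regular forms on the smooth locus extend to any resolution \cite[Theorem 1.4]{GKKP}. Applied to the $\lambda_p$, this shows that the Atiyah class vanishes on a resolution of $\cY_1$. Hence $[\omega]\cdot C=0$.

On the other hand, let $H'$ be a very ample bundle on $X$ that extends to $\cY$. Every $g\in H^0(X,H')$ vanishes on $N$, because $\cZ_g$ is affine and the complement of a dense affine open set has pure codimension one. If $C$ meets $Z$, then either $C$ meets $N$, or $C$ lies in $Z$ and maps onto a curve in $X$. In both cases $H'\cdot C>0$. Since $[\omega]$ is a positive combination of such classes, this is a contradiction.

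(3) If $Z$ is affine, then $N\cap\cY_1$ has pure codimension one in $\cY_1$, so it is empty by (a). Suppose $N\neq\emptyset$. The $\C^*$-action contracts $\Spec R$ to a point, and $\cY$ is proper over $\Spec R$. So $N$ contains a fixed point $y$, say $y\in U_p$. Define
$$\chi(f)=\sum_{i\geq0}\frac1{i!}(\partial_p^if)(y),\qquad f\in\OO(U_p).$$
Homogeneous functions of nonzero degree vanish at $y$, so for $f$ homogeneous only the term $i=\deg f$ can be nonzero. By the Leibniz rule $\chi$ is a character, and $\chi(t)=1$. It therefore defines a point $x\in\cY_1=Z$.

We have $\chi(f)=0$ if $\deg f<0$, and $\chi(f)=f(y)$ if $\deg f=0$. This means that $\tau\cdot x\to y$ as $\tau\to0$. But in the vector bundle $\cZ$, the point $\tau\cdot x$ tends to the zero section. Hence $y\in\cZ$, a contradiction.

So $\cZ=\cY$ is proper over $\Spec R$. The common zero set of the elements of $R$ of positive degree is then compact and conic, so it is the zero section. Thus $\zeta$ is semiample.
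\end{proof}

\section{Quantizing symmetric tensors as global differential operators}

Put $S=\OO(T^*X)=H^0(X,\Sym TX)$.

\begin{prop}\label{prop:lift}
Suppose that $X$ is projective and $\PP(TX)$ is of Fano type. Then $\gr H^0(X,\D_{h,\beta})=S$ for every $h\in\C$ and every closed $(1,1)$-form $\beta$.
\end{prop}

\begin{proof}
The algebra $S$ is finitely generated of dimension $2n$, and $\Spec S$ is a conical symplectic variety \cite{FL}. The variety $\cY(T^*X)$ of \eqref{eq:model} is projective, birational and crepant over it. Running the minimal model program on an equivariant resolution \cite{BCHM}, we obtain a $\C^*$-equivariant $\Q$-factorial terminalization of $\cY(T^*X)$. It is an isomorphism over the smooth open set $T^*X$, and it is also a $\Q$-factorial terminalization of $\Spec S$. Its smooth locus $M\supset T^*X$ is symplectic, and by \cite[Section 2.1]{Los},
$$\OO(M)=S,\qquad H^1(M,\OO_M)=H^2(M,\OO_M)=0.$$
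By \cite{BK} and \cite[Section 3.1]{Los}, these vanishings imply that $M$ has a graded quantization $\mathcal A$. This is a $\C^*$-equivariant sheaf of flat complete $\C[[\hbar]]$-algebras, with $\deg\hbar=1$ and $\mathcal A/\hbar\mathcal A=\OO_M$, whose commutator induces the Poisson bracket.

The homogeneous sections of $\mathcal A$ of degree $m$ over the sets $T^*U$, $U\subset X$, form a sheaf $\D^{\leq m}$ on $X$. Multiplication by $\hbar$ embeds $\D^{\leq m-1}$ in $\D^{\leq m}$, with quotient $\Sym^mTX$. The union $\D$ is thus a TDO. TDOs are classified by $H^1(X,\Omega^1_{cl})$, which here equals $H^{1,1}(X)$, so $\D\cong\D_{1,\beta_0}$ for some $\beta_0$. Since $H^1(M,\OO_M)=0$, every homogeneous element of $S$ lifts to a homogeneous section of $\mathcal A$. This proves the assertion for $(1,\beta_0)$.

Any $L\in\Pic X$ extends from $T^*X$ to an equivariant line bundle on $M$. Since $H^2(M,\OO_M)=0$, its transition functions lift, order by order in $\hbar$, to a homogeneous cocycle in $\mathcal A^\times$. This defines a locally free $\mathcal A$-module of rank one, whose sections of degree zero over $T^*X$ form $L$. Its endomorphism sheaf is another graded quantization of $M$, with TDO $L\otimes\D\otimes L^{-1}$. So the assertion holds for $h=1$ and all classes in $[\beta_0]+\Pic X$.

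Finally, use the cocycles $d\log g_{ij}$ of a basis of $\Pic X$ to realize the $\D^{\leq m}_{h,\beta}$ as an algebraic family of vector bundles over $\C\times H^{1,1}(X)$. We always have
$$\dim H^0(X,\D^{\leq m}_{h,\beta})\leq\sum_{i\leq m}\dim S_i.$$
By semicontinuity, the set where equality holds is Zariski closed. It is invariant under scaling and contains $\{1\}\times([\beta_0]+\Pic X)$. Hence it is the whole space.
\end{proof}

\begin{thm}\label{thm:global}
Suppose that $X$ is projective and $\PP(TX)$ is of Fano type, so that $S$ is finitely generated of dimension $2n$. For every $\omega$, $\alpha$ and $k\neq0$, we have $\gr C^\infty_{\alpha,k}(X)=S$, and $ev_k$ is surjective on global sections. Moreover $\cQ(X)=\iota^*\OO(Z)$, and $\sigma$ is injective on $C^\infty_{\alpha,k}(X)$ for all $k$ outside a countable set.
\end{thm}

\begin{proof}
The first assertion follows from \eqref{eq:level} and Proposition \ref{prop:lift}. The same proposition shows that $\dim H^0(X,\D^{\leq m}_{h,\omega-\alpha(h)})$ is constant in $h\in\C$. By cohomology and base change, $H^0(X,\D^{\leq m}_{\hbar,\omega-\alpha})$ is a free $\C[\hbar]$-module with these spaces as its fibers.

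Now use \eqref{eq:symbol}. The fiber at $1/k$ gives the surjectivity of $ev_k$. The fiber at $0$ shows that every element of $\iota^*\OO(Z)$ is a classical limit, and Lemma \ref{lem:limits} gives the other inclusion. The symbol map is polynomial in $\hbar$ and injective at $\hbar=0$. So for each $m$ it is injective at all but finitely many values of $\hbar$.
\end{proof}

\begin{thm}\label{thm:main}
For any compact K\"ahler manifold $(X,\omega)$ and any $\alpha$, conditions (1)--(4) of Theorem \ref{intro:main} are equivalent. They hold if and only if $W$ is projective and of Fano type.
\end{thm}

\begin{proof}
By Lemma \ref{lem:limits}, each of (1), (2) and (3) implies the hypothesis of Proposition \ref{prop:fano}, so it implies that $W$ is of Fano type. This in turn implies (3) and (4), by Proposition \ref{prop:model}.

Assume (4). Proposition \ref{prop:lift} at $(0,\omega)$ says that restriction $R\to S$ to the divisor $P=\PP(TX)\subset W$ is surjective. So $\dim R_m=\sum_{i\leq m}\dim S_i$, and $\zeta$ is big. A klt boundary on $P$ that is $\Q$-linearly equivalent to $-K_P=n\zeta|_P$ is the restriction of an effective $B\sim_\Q n\zeta$. By inversion of adjunction, $(W,P+B)$ is plt near $P$. For small rational $\epsilon>0$, the divisor
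$$(1-\epsilon)P+(1+\epsilon/n)B\sim_\Q-K_W$$
is then a klt boundary near $P$. So $(W,\mathfrak b_r^{(n+1)/r})$ is klt near $P$ for sufficiently divisible $r$. Away from $P$ the ideal $\mathfrak b_r$ is trivial, since $t^r\in R_r$. Thus $W$ is of Fano type, and (3) holds.

By Theorem \ref{thm:global}, the functions that embed $Z$ restrict to elements of $\cQ(X)$, and this gives (2). On a totally real submanifold of $\C^N$, polynomials are locally dense in the $C^\infty$ topology, by the Baouendi--Treves theorem \cite[Chapter II]{BCH}. As $\cQ(X)=\iota^*\OO(Z)$ is an algebra, (1) follows.
\end{proof}

\begin{thm}\label{thm:affine}
The canonical extension $Z$ is affine if and only if $TX$ is nef and big.
\end{thm}

\begin{proof}
If $Z$ is affine, then $W$ is of Fano type by Proposition \ref{prop:fano}. By Proposition \ref{prop:model}, the restriction of $\zeta$ to $\PP(TX)$ is big and semiample. So $TX$ is nef and big.

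The converse is \cite[Theorem 1.2]{HP}, and it also follows from the above. If $TX$ is nef and big, then $\PP(TX)$ is weak Fano, so $W$ is of Fano type and $Z$ is quasi-affine. The divisor $\PP(TX)\in|\zeta|$ has nef normal bundle, so $\zeta$ is nef, hence semiample. Its complement $Z$ is therefore proper over an affine variety. Being quasi-affine, it is affine.
\end{proof}

\section{Examples: K\"ahler quotients and obstructions}

\begin{eg}\label{eg:quotient}
Let $X$ be a compact K\"ahler quotient of $\C^N$ by a compact group $K\subset U(N)$, at a central level $\lambda$ on which $K$ acts freely. Give $X$ the quotient metric. This includes all projective toric manifolds. Here $Z$ is the quotient by $K_\C$ of the set of pairs $(v,\xi)\in T^*\C^N$ with $v$ stable and complex moment map $\lambda$. The section $\iota$ is induced by $v\mapsto(v,\bar v)$ on the level set of the real moment map.

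So $\iota^*\OO(Z)$ contains all $K$-invariant polynomials in $v$ and $\bar v$, and these are dense in $C^\infty(X)$. Proposition \ref{prop:fano} applies, and $\cQ(X)$ is dense in $C^\infty(X)$ by Theorem \ref{thm:global}. By Theorem \ref{thm:main}, local density then holds for every K\"ahler metric on $X$, in every class. In particular, density does not force $X$ to be homogeneous.
\end{eg}

\begin{eg}
Condition (4) implies that $X$ is rationally connected and that $TX$ is big. So for tori, Calabi--Yau manifolds, manifolds of general type and irrational ruled surfaces, $\cQ(X)$ is not dense in $C^\infty(X)$ for any $\omega$ and $\alpha$. The same is true for cubic surfaces, whose tangent bundles are not big \cite{Mal}.
\end{eg}

\begin{rmk}\label{rmk:open}
Condition (4) is necessary for density of $\cQ(X)$ on all of $X$, and sufficient for local density. Beyond Example \ref{eg:quotient}, we have not determined which metrics give density on all of $X$. We also do not treat limits of quantizable functions of unbounded order, or the part of \cite[Conjecture 1.1]{HP} about when $Z$ is Stein. By Theorem \ref{thm:affine}, the assertion that only flag manifolds have affine canonical extensions is now equivalent to the Campana--Peternell conjecture for manifolds with big tangent bundle.
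\end{rmk}

\appendix
\section{Proofs of Lemmas \ref{lem:fujita} and \ref{lem:green}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:fujita}]
Put $v=(\vol\zeta)^{1/d}$ and let $l$ be a large integer. Fujita approximation gives a smooth model $Y_0\to W$ and a decomposition $(l+e)\zeta\sim_\Q N+E_0$, with $N$ ample, $E_0$ effective and $(N^d)^{1/d}\geq(l+e)v-1/l$. Put
$$D=K_{Y_0}+N\sim_\Q l\zeta+K_{Y_0/W}-E_0.$$
Fix an ample $H$ on $W$ with $H+K_W$ effective. By Siu's inequality,
$$\vol D\geq\vol(N-H)\geq N^d-d\,N^{d-1}\cdot H\geq(lv)^d-O(l^{d-1}).$$

By \cite{BCHM}, the big adjoint divisor $D$ has an ample model, which is a birational contraction of $Y_0$. On a common resolution $Y$ we can write $D\sim_\Q P+G$. Here $P$ is the pull-back of an ample divisor on the ample model, $P^d=\vol D$, and $G\geq0$. Both $G$ and $K_{Y/Y_0}$ are exceptional over the ample model, so their products with $P^{d-1}$ vanish.

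Since $K_{Y_0/W}$ is exceptional over $W$, it lies in the fixed part of every multiple of $l\zeta+K_{Y_0/W}$. Hence $E=(G+E_0-K_{Y_0/W})/l$ is effective, and $\zeta\sim_\Q\Lambda+E$ with $\Lambda=P/l$. So $\lambda=(P^d)^{1/d}$ satisfies $\lambda\leq lv$, and $\lambda/l\to v$ as $l\to\infty$.

The orthogonality estimate \cite[Theorem 4.1]{BDPP} states that $(E\cdot\Lambda^{d-1})^2\leq C(\vol\zeta-\Lambda^d)$. Hence $E\cdot\Lambda^{d-1}\to0$, and so $K_W\cdot\Lambda^{d-1}\to-ev^d$. By the Khovanskii--Teissier inequality,
$$K_Y\cdot P^{d-1}=P^d-N\cdot P^{d-1}\leq\lambda^{d-1}\big(\lambda-(l+e)v+1/l\big)\leq\lambda^{d-1}(1/l-ev).$$
Thus $\limsup K_{Y/W}\cdot\Lambda^{d-1}\leq0$.

This gives the required inequalities for large $l$, with $\Lambda$ nef and big. They are preserved by pull-back to a higher model. By Kodaira's lemma, an arbitrarily small perturbation then makes $\Lambda$ ample and keeps $E$ effective.
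\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Let $M$ be the least number such that $v\leq\bar v+M$ for all smooth $v$ with $\Delta v\geq-1$. Equivalently, $-M$ is the minimum of the mean-zero Green function of $-\Delta$. We bound $M$, and may assume $M\geq4$. Below, $C$ depends only on $d$ and $C_0$.

Let $\Delta u=g$ with $g$ smooth, $|g|\leq1$ and $\bar u=0$. Put $\tau=M^{-1/2}$ and solve
$$(\omega_Y+dd^c\varphi)^d=b^d(1+\tau g)^d\omega_Y^d.$$
Since $\bar g=0$, the constant $b$ satisfies $\max(2/3,1-C\tau^2)\leq b\leq1$. The arithmetic-geometric mean inequality gives $1+\Delta\varphi\geq b(1+\tau g)$, so $\Delta(\varphi-b\tau u)\geq-C\tau^2$. By the definition of $M$, we get $-b\tau u\leq C_0+C\tau^2M$. The same argument applies to $-u$, so $|u|\leq C\sqrt M$.

Now let $\Delta v\geq-1$. Then $\|\Delta v\|_{L^1}\leq2$, and by duality $\|v-\bar v\|_{L^1}\leq C\sqrt M$. For a suitable $C'=C'(d,C_0)$, the compact set $\Sigma=\{v\geq\bar v+C'\sqrt M\}$ therefore has measure less than $3^{-d}$. Choose a smooth probability density $0<g\leq3^d$ equal to $3^d$ on $\Sigma$, and solve $(\omega_Y+dd^c\varphi)^d=g\,\omega_Y^d$. On $\Sigma$ we have $\Delta(v+\varphi)\geq1$, so $v+\varphi$ attains its maximum outside $\Sigma$. Hence $M\leq C'\sqrt M+C_0$, which bounds $M$.

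Adding $M$ to the Green function gives a symmetric kernel $G\geq0$ with
$$\int G(x,y)\,d\nu_Y(y)=M,\qquad w(x)-\bar w=-\int G(x,y)\,\Delta w(y)\,d\nu_Y(y).$$
This proves (1) and the first part of (2).

For the last assertion, suppose first that $w$ is smooth. Integrating $\Delta w$ against the truncation of $w-\bar w$ at $\pm T$ gives
$$\int_{\{|w-\bar w|<T\}}|\partial w|^2d\nu_Y\leq TC_1.$$
The general case of this inequality follows by smoothing with the heat kernel and applying Fatou's lemma. Together with $\nu_Y\{|w-\bar w|\geq T\}\leq MC_1/T$, it gives the stated bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCH} S. Berhanu, P. Cordaro and J. Hounie, \emph{An introduction to involutive structures}, Cambridge University Press, 2008.

\bibitem{BK} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004), 559--592.

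\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004), 45--76.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{CLL} K. Chan, N. C. Leung and Q. Li, \emph{Quantizable functions on K\"ahler manifolds and non-formal quantization}, arXiv:2210.02008.

\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, arXiv:2003.08178.

\bibitem{Enoki} I. Enoki, \emph{Stability and negativity for tangent sheaves of minimal K\"ahler spaces}, Lecture Notes in Math. \textbf{1339}, Springer, 1988, 118--126.

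\bibitem{FL} B. Fu and J. Liu, \emph{Symplectic singularities arising from algebras of symmetric tensors}, 2025; see also the introduction of arXiv:2502.06383.

\bibitem{GKKP} D. Greb, S. Kebekus, S. Kov\'acs and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.

\bibitem{GW} D. Greb and M. L. Wong, \emph{Canonical complex extensions of K\"ahler manifolds}, J. Lond. Math. Soc. \textbf{101} (2020), 786--827.

\bibitem{GT} V. Guedj and T. D. T\^o, \emph{K\"ahler families of Green's functions}, J. \'Ec. polytech. Math. \textbf{12} (2025).

\bibitem{GuW} S. Gukov and E. Witten, \emph{Branes and quantization}, Adv. Theor. Math. Phys. \textbf{13} (2009), 1445--1518.

\bibitem{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{HP} A. H\"oring and T. Peternell, \emph{Stein complements in compact K\"ahler manifolds}, arXiv:2111.03303.

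\bibitem{Kol} S. Ko\l odziej, \emph{The Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52} (2003), 667--686.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Los} I. Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, arXiv:1605.00592.

\bibitem{Mal} D. Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity}, arXiv:2002.11010.

\bibitem{Nam} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 259--314.

\bibitem{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{Yau} Y. Yau, \emph{Categorical quantization on K\"ahler manifolds}, arXiv:2408.17201.

\bibitem{Zhang} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.

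\end{thebibliography}
\end{document}
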